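\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{\bf\Large Two-Weight Characterizations of Singular Integrals
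with Arbitrary Matrix Weights and Their Applications
\footnotetext{2020 {\it Mathematics Subject Classification}.
Primary 42B20; Secondary 47A56, 42B25, 35S05.\endgraf
{\it Key words and phrases.} matrix weight, two-weight inequality, testing condition,
Hilbert transform, Riesz transform, Cauchy transform, pseudo-differential operator.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad
Let $\bU$ and $\bV$ be $m\times m$ matrix measures on $\R^n$ without common atoms.
No doubling, $\mathcal A_\infty$, or energy condition is imposed.
We prove that the Hilbert transform is bounded from $L^2(\bU)$ to $L^2(\bV)$
if and only if a Poisson $\mathcal A_2$ condition holds and the operator and its adjoint
can be tested on constant vectors over intervals.
This establishes the matrix form of the Nazarov--Treil--Volberg conjecture.
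The same characterization holds for the Riesz transforms on $\R^n$,
with testing on polynomials of degree less than $n$.
Under the $\mathcal A_2$ condition, testing also characterizes the boundedness of every
smooth Calder\'on--Zygmund or fractional singular integral.
As applications, we obtain the scalar two-weight $T1$ theorem for the Cauchy and the
Beurling transforms in the plane, and a two-weight criterion for
pseudo-differential operators of type $(1,1)$.
The main tool is a Littlewood--Paley inequality which holds for every matrix measure.}
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

The modern theory of matrix weights began with Treil and Volberg \cite{tv97},
who showed that the matrix $\mathcal A_2$ condition characterizes the boundedness of the
Hilbert transform on $L^2(W)$. Nazarov and Treil \cite{nt96} and Volberg \cite{v97}
treated all $p\in(1,\infty)$. The one-weight theory is by now also quantitatively sharp;
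see \cite{nptv,dptv} for $p=2$ and \cite{jqwx,byy} for the recent developments.

In parallel, Roudenko \cite{ro03} introduced matrix-weighted Besov spaces.
Very recently, Bu, Feng, Xue, Yang, and Yuan \cite{bfxyy} asked which assumptions on the
weight such a theory really needs. For $W\in\mathcal A_{p,\infty}$, they proved the
$\varphi$-transform and the molecular characterizations and deduced the boundedness of
pseudo-differential operators of type $(1,1)$. They also showed that, outside this class,
the $\varphi$-transform may be unbounded and the spaces may depend on $\varphi$.
Thus these real-variable tools are not available for general matrix weights.
The spaces $L^2(W)$, however, make sense for every $W$, and one would like to know exactly when
a singular integral is bounded between two of them. This is the two-weight problem.

For scalar measures, Sawyer \cite{s88} solved this problem for fractional and Poisson integrals.
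For the Hilbert transform, Nazarov, Treil, and Volberg \cite{ntv04} conjectured that a Poisson
$A_2$ condition and testing on intervals suffice, and proved this under a side condition.
Their conjecture was settled by Lacey, Sawyer, Shen, and Uriarte-Tuero \cite{lssu} and
Lacey \cite{l14}, and Hyt\"onen \cite{h18} allowed common atoms.
These proofs rely on the fact that the derivative of $1/x$ has one sign, which makes a certain
energy condition necessary. For other kernels, characterizations were obtained under
energy conditions \cite{ssu}, for weights of uniformly full dimension \cite{lw},
for doubling weights \cite{asu}, and, for the Cauchy transform,
when one measure lies on a line \cite{lssuw}.

For matrix measures the sign of the kernel cannot be used in this way, even on the line.
Bickel, Culiuc, Treil, and Wick \cite{bctw} characterized the boundedness of well localized
dyadic operators, and Cruz-Uribe, Isralowitz, and Moen \cite{cim} gave sufficient bump
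conditions for singular integrals. To the best of our knowledge, no characterization
for general matrix measures was known for the Hilbert or the Riesz transforms.

In this article, we give such a characterization (Theorems \ref{main} and \ref{ell}).
The proof uses no sign of the kernel and no energy condition.
Its main points are the following.

\begin{itemize}
\item The $\mathcal A_2$ condition controls a weight together with its Poisson tails,
and the tailed weight is always doubling. We therefore replace the usual averages by
\emph{regularized averages}, which move only in those directions where the mass of a cube
is visible against its tails. They satisfy a Littlewood--Paley inequality for every matrix
measure (Proposition \ref{LP}), which takes the place of the molecular estimates in \cite{bfxyy}.

\item We control the paraproduct built on these averages by comparing them with ratios of
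Newtonian potentials in a higher dimension (Proposition \ref{emb1}).

\item What remains of the operator is driven by a contractive recursion on spaces of
bounded dimension, for which testing implies boundedness (Proposition \ref{emb2}).
\end{itemize}

Several ideas are borrowed. Random grids, good cubes, and the removal of boundary layers come
from Nazarov, Treil, and Volberg \cite{ntv03}. Piecewise polynomial martingales and polynomial
testing appear in \cite{rsw,asu}. Both of our embedding theorems use a device of
Culiuc and Treil \cite{ct}: one adds a multiple of the Carleson measure to the weight and
then extrapolates in this multiple. The necessity of the $\mathcal A_2$ condition is proved
with Schur multipliers, in the spirit of Liaw and Treil \cite{lt}.

Section \ref{s2} contains the statements. Section \ref{s3} develops the estimates which
involve only one measure. In Section \ref{s4} we prove Theorem \ref{main}, and in
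Section \ref{s5} we derive its applications.

We close with some notation. Cubes are translates of $[0,\ell)^n$. A cube $Q$ has center $c_Q$
and edge length $\ell(Q)$, and $tQ$ is its concentric dilate. We write $a\lesssim b$ if
$a\le Cb$, where $C$ depends only on $n$, $m$, and the order $\lambda$ below, and $a\sim b$
if $a\lesssim b\lesssim a$. Further dependence is shown by subscripts.
Inequalities between matrices are understood in the sense of quadratic forms.

\section{Two-Weight Characterizations}\label{s2}

A \emph{matrix measure} is $d\bU=U\,d\mu$, where $\mu$ is a Radon measure on $\R^n$ and
$U$ is a locally integrable function whose values are nonnegative definite $m\times m$ matrices.
The space $L^2(\bU)$ consists of the $\CC^m$-valued functions with
$\|f\|_\bU^2:=\int|U^{1/2}f|^2\,d\mu<\infty$, modulo those of norm zero.
Let $d\bV=V\,d\nu$ be a second matrix measure.

\begin{definition}
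For $\lambda\in(0,n]$, the \emph{Poisson $\mathcal A_2$ constant} $\cA$ of $(\bU,\bV)$ is given by
\[
\cA^2:=\sup_Q\int_{\R^n}
\frac{\tr[\bV(Q)\,d\bU(y)]+\tr[\bU(Q)\,d\bV(y)]}{[\ell(Q)+|y-c_Q|]^{2\lambda}}.
\]
\end{definition}

Throughout, let $D:=\max\{n+1,\lceil2\lambda\rceil\}$ and $\kappa:=\lceil D-\lambda\rceil$, so that
\begin{equation}\label{par}
D>n,\qquad 2\lambda\le D\le\lambda+\kappa,\qquad \kappa\ge D/2.
\end{equation}
Let $\cP$ be the space of $\CC^m$-valued polynomials of degree less than $\kappa$.
In the Calder\'on--Zygmund case $\lambda=n$, we have $D=2n$ and $\kappa=n$.

\begin{definition}
A \emph{kernel of order $\lambda$} is a scalar Borel function $K$ on $\R^n\times\R^n$,
smooth off the diagonal, such that
\[
|\partial_x^a\partial_y^bK(x,y)|\le|x-y|^{-\lambda-|a|-|b|}
\quad\text{for } x\ne y\text{ and }|a|,|b|\le\kappa.
\]
It is \emph{truncated} if $|K(x,y)|(1+|x-y|)^{\lambda+1}$ is bounded.
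In this case, for compactly supported $f$ and $g$, let
\[
Tf(x):=\int K(x,y)\,d\bU(y)f(y),\qquad
T^*g(y):=\int\overline{K(x,y)}\,d\bV(x)g(x).
\]
The \emph{testing constant} $\cT=\cT(T)$ is the least constant such that,
for all cubes $Q$ and all $p\in\cP$,
\begin{equation}\label{test}
\|\one_QT(\one_Qp)\|_\bV\le\cT\|\one_Qp\|_\bU,\qquad
\|\one_QT^*(\one_Qp)\|_\bU\le\cT\|\one_Qp\|_\bV.
\end{equation}
\end{definition}

We write $\|T\|$ for the norm from $L^2(\bU)$ to $L^2(\bV)$. Our main result reads as follows.

\begin{theorem}\label{main}
Let $\lambda\in(0,n]$. For any matrix measures $\bU,\bV$ and any truncated kernel of order $\lambda$,
\[
\cT\le\|T\|\le C(\cA+\cT),
\]
where $C$ depends only on $n$, $m$, and $\lambda$.
\end{theorem}

For the classical operators, $\cA<\infty$ is also necessary.
An \emph{elliptic family of order $\lambda$} is a finite family $\{k_j\}$ of smooth functions on
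$\R^n\setminus\{0\}$ which are homogeneous of degree $-\lambda$ and have no common zero.
The Hilbert kernel, the family of all Riesz kernels, the Cauchy and the Beurling kernels,
and $|x|^{-\lambda}$ are examples. Fix a smooth $\eta$ with
$\one_{\{|x|\le1\}}\le\eta\le\one_{\{|x|\le2\}}$. For $\varepsilon\in(0,\frac12)$, let
$T_{j,\varepsilon}$ have the kernel $(k_j\eta_\varepsilon)(x-y)$, where
$\eta_\varepsilon(x):=\eta(\varepsilon x)-\eta(x/\varepsilon)$.
As usual, boundedness of the singular integrals means uniform boundedness of these truncations.

\begin{theorem}\label{ell}
Let $\{k_j\}$ be an elliptic family of order $\lambda\in(0,n]$, and assume that
$\bV(\{x\})\bU(\{x\})=0$ for all $x$. Then
\[
\sup_{j,\varepsilon}\|T_{j,\varepsilon}\|\sim\cA+\sup_{j,\varepsilon}\cT(T_{j,\varepsilon}),
\]
where the constants may also depend on $\{k_j\}$ and $\eta$.
\end{theorem}

For the Hilbert transform, $\cP=\CC^m$. Theorem \ref{ell} is then the matrix form of the
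Nazarov--Treil--Volberg conjecture, and its case $m=1$ is the theorem of \cite{lssu,l14}.
In the plane, polynomials can be dispensed with for the two holomorphic kernels.

\begin{theorem}\label{cauchy}
Let $m=1$, let $\mu,\nu$ be Radon measures on $\CC$ without common atoms, and let $T_\varepsilon$ be
the truncations associated with $k(z)=z^{-\lambda}$, where $\lambda\in\{1,2\}$.
Let $\cT_0$ be the least constant such that, for all squares $Q$ and all $\varepsilon$,
\[
\int_Q|T_\varepsilon\one_Q|^2\,d\nu\le\cT_0^2\mu(Q),\qquad
\int_Q|T_\varepsilon^*\one_Q|^2\,d\mu\le\cT_0^2\nu(Q).
\]
Then $\sup_\varepsilon\|T_\varepsilon\|\sim\cA+\cT_0$.
\end{theorem}

Finally, let $u\in(-n,0]$ and $\sigma\in\dot S^u_{1,1}$, that is,
$|\partial_x^a\partial_\xi^b\sigma(x,\xi)|\le C_{a,b}|\xi|^{u+|a|-|b|}$ for all $a,b$.
For $N\in\mathbb N$, let $\sigma_N(x,\xi):=\sigma(x,\xi)[\eta(2^{-N}\xi)-\eta(2^N\xi)]$.
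We denote by $\operatorname{Op}(\sigma)$ the pseudo-differential operator with symbol $\sigma$.

\begin{corollary}\label{pdo}
Let $W_0^{-1}$ and $W_1$ be matrix weights such that $(W_0^{-1}dx,W_1dx)$ satisfies $\cA<\infty$ with
$\lambda=n+u$. Then the operators $\operatorname{Op}(\sigma_N)$ are uniformly bounded from $L^2(W_0)$
to $L^2(W_1)$ if and only if the operators $f\mapsto\operatorname{Op}(\sigma_N)(W_0^{-1}f)$ satisfy
\eqref{test} uniformly. In this case,
$\|\operatorname{Op}(\sigma)f\|_{L^2(W_1)}\le C\|f\|_{L^2(W_0)}$ for all Schwartz functions $f$.
\end{corollary}

\begin{remark}
Our results concern $L^2$ and isotropic dilations, and common atoms are not treated.
We do not know whether the degree of the test polynomials can be lowered for the Riesz
transforms when $n\ge2$.
\end{remark}

\section{Real-Variable Estimates for an Arbitrary Matrix Measure}\label{s3}

In this section, $\bU$ vanishes outside $\Omega:=[-1,2)^n$ and $\|\cdot\|:=\|\cdot\|_\bU$.
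Let $\cR$ be the range of $\bU(\Omega)$; it contains every vector $\int d\bU\,h$.
For a cube $Q$, let
\[
\omega_Q(y):=\Big[1+\frac{|y-c_Q|}{\ell(Q)}\Big]^{-D},\qquad
P_Q:=\int\omega_Q\,d\bU,\qquad \|h\|_Q:=\|\omega_Q^{1/2}h\|.
\]
The matrix $P_Q$ is positive definite on $\cR$, and all inverses are taken on $\cR$.
Vectors are identified with constant functions, so $\|e\|_Q^2=\langle P_Qe,e\rangle$.

Fix $v\in[0,1)^n$. Let $\cD_k:=\{v+2^{-k}(j+[0,1)^n):j\in\mathbb Z^n\}$ and
$\cD:=\bigcup_{k\ge0}\cD_k$. The $j$-th ancestor of $I\in\cD$ is $I^{(j)}$.
The function $\omega_I$ is comparable to a constant on each cube of edge length at most $\ell(I)$.
Since $D>n$, for $I\in\cD_k$ and $t\ge0$,
\begin{equation}\label{sum}
\sum_{L\in\cD_k}\omega_L\lesssim1,\qquad
\sum_{L\in\cD_{k+t}}\omega_I(c_L)\,\omega_L\lesssim\omega_I.
\end{equation}
At a point $y$, the second bound follows from the first one if $|y-c_I|\le\ell(I)$, and also for the
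terms with $|c_L-c_I|\ge|y-c_I|/2$. For the other terms, use
$\omega_L(y)\lesssim2^{-tD}\omega_I(y)$ and $\sum_L\omega_I(c_L)\lesssim2^{tn}$.

Let $X_I:=\{\one_Ip:p\in\cP\}\subset L^2(\bU)$, and let $E_k$ be the orthogonal projection onto
$\bigoplus_{I\in\cD_k}X_I$. For $I\in\cD_k$, let $\Delta_I:=\one_I(E_{k+1}-E_k)$.
The $\Delta_I$ are mutually orthogonal projections which annihilate $\cP$.
Continuous functions are dense in $L^2(\bU)$, and hence $E_kf\to f$.

\subsection{Regularized Averages}

Let $f\in L^2(\bU)$ and $k_0\ge0$. The \emph{regularized averages} $\alpha_I\in\cR$ of $f$,
started at generation $k_0$, are defined as follows. Set $\alpha_I:=\delta_I:=0$ in all generations
less than $k_0$ (including generation $-1$), and otherwise
\[
\delta_I:=[\bU(I)+P_I]^{-1}\int_Id\bU\,(f-\alpha_{I^{(1)}}),\qquad
\alpha_I:=\alpha_{I^{(1)}}+\delta_I.
\]
Without the term $P_I$, these would be the usual weighted averages.
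For $I\in\cD_k$ with $k\ge k_0$, the definition gives
\begin{equation}\label{mom}
\int_Id\bU\,(f-\alpha_I)=P_I\delta_I,
\end{equation}
and therefore
\begin{equation}\label{pyth}
\|\one_I(f-\alpha_{I^{(1)}})\|^2
=\|\one_I(f-\alpha_I)\|^2+\|\one_I\delta_I\|^2+2\|\delta_I\|_I^2.
\end{equation}
Summing over $I$ and telescoping in $k$, we obtain
\begin{equation}\label{energy}
\sum_{k\ge0}\epsilon_k^2\le\|f\|^2,\quad\text{where}\quad
\epsilon_k^2:=\sum_{I\in\cD_k}\|\delta_I\|_I^2.
\end{equation}

For $I\in\cD_k$, let $\mathcal M_I$ be the set of scalar functions $\phi$ such that $|\phi|\le\omega_I$ and
$|\phi(y)-\phi(y')|\le\omega_I(y)|y-y'|/\ell(I)$ whenever $y$ and $y'$ lie in the same cube of $\cD_k$.
Define the seminorm
\[
\Lambda_I(h):=\sup\Big\{\Big|\Big\langle\int\phi\,d\bU\,h,e\Big\rangle\Big|:
\phi\in\mathcal M_I,\ e\in\cR,\ \|e\|_I\le1\Big\}.
\]
By the Cauchy--Schwarz inequality, $\Lambda_I(h)\le\|h\|_I$.

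\begin{definition}
A finite family $\cG\subset\cD$ is \emph{$C_0$-interior} if, for every $I\in\cG$ and every ancestor
$L=I^{(j)}\in\cD$, $j\ge0$, we have $\omega_I\le C_02^{-j(n+1/2)}\omega_L$ on $\R^n\setminus L$.
\end{definition}

\begin{proposition}\label{LP}
If $\cG$ is $C_0$-interior, then
\[
\sum_{k\ge k_0}\sum_{I\in\cG\cap\cD_k}
\big[\Lambda_I(f-\alpha_I)^2+\Lambda_I(E_kf-\alpha_I)^2\big]\lesssim_{C_0}\|f\|^2.
\]
\end{proposition}

\begin{proof}
Let $A_k:=\sum_{L\in\cD_k}\one_L\alpha_L$ and $d_k:=\sum_{L\in\cD_k}\one_L\delta_L$.
Note that $\|d_k\|\lesssim\epsilon_k$. It is enough to bound the sums corresponding to
$A_k-\alpha_I$, $f-A_k$, and $f-E_kf$.

\emph{The term $A_k-\alpha_I$.} We have $A_k-\alpha_I=\sum_{j=0}^k(d_{k-j}-\delta_{I^{(j)}})$, and the
$j$-th summand vanishes on $I^{(j)}$. Each $L\in\cD_{k-j}$ contains $2^{jn}$ cubes of $\cD_k$.
Thus, by the interior property and \eqref{sum},
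\[
\sum_{I\in\cG\cap\cD_k}\|d_{k-j}-\delta_{I^{(j)}}\|_I^2
\le C_02^{-j/2}\sum_{L\in\cD_{k-j}}\|d_{k-j}-\delta_L\|_L^2
\lesssim C_02^{-j/2}\epsilon_{k-j}^2.
\]
Now sum over $k$, and use \eqref{energy} and Minkowski's inequality in $j$.

\emph{The term $f-A_k$.} Let $\phi\in\mathcal M_I$ and $\|e\|_I\le1$.
Sampling $\phi$ at the centers of dyadic cubes, we write $\phi=\sum_{t\ge0}\psi_t$, where $\psi_t$
is constant on each cube of $\cD_{k+t}$ and $|\psi_t|\lesssim2^{-t}\omega_I$. By \eqref{mom},
\[
\int\psi_t\,d\bU\,(f-A_k)=\sum_{L\in\cD_{k+t}}\psi_t(c_L)P_L\delta_L
+\sum_{i=1}^t\int\psi_t\,d\bU\,d_{k+i}.
\]
Let $b_{I,t}^2:=\sum_{L\in\cD_{k+t}}\omega_I(c_L)\|\delta_L\|_L^2$.
From \eqref{sum} we get $\sum_{L\in\cD_{k+t}}\omega_I(c_L)\|e\|_L^2\lesssim1$.
Hence, after pairing with $e$, the first sum is $O(2^{-t}b_{I,t})$. The $i$-th term of the second sum is
$O(2^{-t}\|d_{k+i}\|_I)=O(2^{-t}b_{I,i})$. It follows that
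$\Lambda_I(f-A_k)\lesssim\sum_{t\ge0}2^{-t}b_{I,t}$.
Since $\sum_{I\in\cD_k}b_{I,t}^2\lesssim\epsilon_{k+t}^2$, we conclude by \eqref{energy}.

\emph{The term $f-E_kf$.} It equals $\sum_{t\ge0}f_{k+t}$, where $f_i:=(E_{i+1}-E_i)f$.
As $\int_Ld\bU\,f_{k+t}=0$ for $L\in\cD_{k+t}$, we may subtract $\phi(c_L)$ from $\phi$ on each such $L$.
This yields $\Lambda_I(f_{k+t})\lesssim2^{-t}\|f_{k+t}\|_I$.
An application of \eqref{sum} and $\sum_i\|f_i\|^2\le\|f\|^2$ finishes the proof.
\end{proof}

\subsection{Two Embedding Theorems}

We use the following form of the extrapolation device from \cite{ct}.

\begin{lemma}\label{extra}
Let $Y$ be a linear operator with spectrum in $[0,1]$ on a space of dimension at most $d$.
For every seminorm $\rho$ and every vector $e$,
$\rho(e)^2\le C_d\sum_{s=1}^d\rho((1+sY)^{-1}e)^2$.
\end{lemma}

\begin{proof}
The adjugate $\det(1+sY)(1+sY)^{-1}$ is a polynomial in $s$ of degree less than $d$, equal to the identity
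at $s=0$. Apply Lagrange interpolation at $s=1,\dots,d$, and note that $1\le\det(1+sY)\le(1+d)^d$ there.
\end{proof}

\begin{proposition}\label{emb1}
Let $\cG\subset\bigcup_{k\ge k_0}\cD_k$ be $C_0$-interior, and let $M_I\ge0$ be operators on $\cR$ with
\begin{equation}\label{carl}
\sum_{L\in\cG}\Big[1+\frac{\ell(L)+|c_L-c_I|}{\ell(I)}\Big]^{-D}M_L\le P_I
\quad\text{for all }I\in\cG.
\end{equation}
Then $\sum_{I\in\cG}\langle M_I\alpha_I,\alpha_I\rangle\lesssim_{C_0}\|f\|^2$.
\end{proposition}

\begin{proof}
Regard $\R^n$ as a coordinate subspace of $\R^{D+2}$. Let $G$ be the Newtonian potential there, so that
$G$ has the kernel $c|z-z'|^{-D}$ and $-\nabla^2G$ is the identity.
Let $B_I$ be the ball with center $(c_I,\ell(I),0,\dots,0)$ and radius $\ell(I)/2$.
Choose $\chi_I\in C_c^\infty(B_I)$ with integral $1$ and $0\le\chi_I\lesssim\ell(I)^{-D-2}$.
Convolving the measures $d\bU$, $d\bU\,f$, and $|U^{1/2}f|^2d\mu$ with one nonnegative radial mollifier
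of radius less than $\min_\cG\ell(I)/4$, we obtain smooth compactly supported functions $U_0$, $h_0$, and $g_0$.
They satisfy $\int g_0=\|f\|^2$ and
\begin{equation}\label{pos}
g_0-2\re\langle h_0,e\rangle+\langle U_0e,e\rangle\ge0\quad\text{for all }e\in\cR.
\end{equation}
By the mean value property, the mollification does not change the potentials on any $B_I$.
For $z\in B_I$ and $y\in\R^n$, we have $|z-y|\sim\ell(I)+|y-c_I|$ and
$G\chi_L(z)\lesssim[\ell(I)+\ell(L)+|c_I-c_L|]^{-D}$.
Thus, by \eqref{carl}, $M:=c_1\sum_{I\in\cG}\chi_IM_I$ satisfies $GM\le GU_0$ on every $B_I$,
for a small constant $c_1>0$.

For $s\ge0$, let
\[
W:=G(U_0+sM),\qquad F:=Gh_0,\qquad \beta_s:=W^{-1}F,\qquad \Phi:=\langle F,\beta_s\rangle.
\]
Since $W\partial_j\beta_s=\partial_jF-(\partial_jW)\beta_s$, differentiation gives
\[
\partial_j^2\Phi=2\re\langle\partial_j^2F,\beta_s\rangle-\langle(\partial_j^2W)\beta_s,\beta_s\rangle
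+2\langle W\partial_j\beta_s,\partial_j\beta_s\rangle.
\]
Summing over $j$ and using \eqref{pos}, we find that
$\nabla^2\Phi\ge s\langle M\beta_s,\beta_s\rangle-g_0$.
Moreover, \eqref{pos} shows that $0\le\Phi\le Gg_0$, which tends to $0$ at infinity.
Hence there are arbitrarily large radii at which the spherical mean of $\Phi$ has a nonpositive derivative.
The integral of $\nabla^2\Phi$ over the corresponding balls is nonpositive, and so
$s\int\langle M\beta_s,\beta_s\rangle\le\|f\|^2$.
On $B_I$ we have $\beta_s=(1+sY)^{-1}\beta_0$, where $Y:=(GU_0)^{-1}GM$ has spectrum in $[0,1]$.
Lemma \ref{extra} now gives
\[
\sum_{I\in\cG}\int\chi_I\langle M_I\beta_0,\beta_0\rangle\lesssim\|f\|^2.
\]

It remains to compare $\beta_0$ with $\alpha_I$. For $z\in B_I$, the function
$\phi(y):=\ell(I)^D|z-y|^{-D}$ is comparable to $\omega_I$ and is a bounded multiple of an element of
$\mathcal M_I$. The vector $e:=\beta_0(z)-\alpha_I$ satisfies
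$\int\phi\,d\bU\,e=\int\phi\,d\bU\,(f-\alpha_I)$.
Pairing with $e$, we get $\|e\|_I\lesssim\Lambda_I(f-\alpha_I)$.
Since $M_I\lesssim P_I$ by \eqref{carl}, the claim follows from Proposition \ref{LP}.
\end{proof}

For $I\in\cD_k$ with $k\ge k_0$, define the \emph{residual}
\[
F_I=F_I[f,k_0]:=\one_I(E_kf-\alpha_I)\in X_I.
\]

\begin{proposition}\label{emb2}
Let $Q\in\cD_0$. For dyadic $I\subset Q$, let $R_I$ be linear maps from $X_I$ to a Hilbert space,
only finitely many of them nonzero. Assume that, for every $k\ge0$, every $L\in\cD_k$ contained in $Q$,
and every $h\in X_L$,
\begin{equation}\label{free}
\sum_{I\subset L}\|R_IF_I[h,k]\|^2\le\|h\|^2.
\end{equation}
Then $\sum_{I\subset Q}\|R_IF_I[f,0]\|^2\lesssim\|\one_Qf\|^2$ for all $f\in L^2(\bU)$.
\end{proposition}

\begin{proof}
For $h\in X_I$, let $C_Ih:=h-\one_I[\bU(I)+P_I]^{-1}\int d\bU\,h$.
By \eqref{pyth}, $C_I$ is a contraction on $X_I$.
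For $I\in\cD_k$, let $F_I^-:=\one_I(E_kf-\alpha_{I^{(1)}})$.
With $I'$ running over the children of $I$, we have
\[
F_I=C_IF_I^-,\qquad \sum_{I'}F_{I'}^-=F_I+\Delta_If.
\]
Write the left-hand side of \eqref{free} as $\langle Y_Lh,h\rangle$, where $0\le Y_L\le1$ on $X_L$.
An element $h$ of $X_I$ has no martingale differences inside $I$, so the recursion shows that
\begin{equation}\label{gram}
\langle Y_Ih,h\rangle=\|R_IC_Ih\|^2+\sum_{I'}\langle Y_{I'}\one_{I'}C_Ih,\one_{I'}C_Ih\rangle.
\end{equation}
Now consider $F_I=F_I[f,0]$. For $s>0$, let
\[
\Psi_I:=\min_{h\in X_I}\big[\|F_I^--h\|^2+s\langle Y_Ih,h\rangle\big].
\]
The minimum is attained at $h_I:=(1+sY_I)^{-1}F_I^-$.
Use $\one_{I'}C_Ih_I$ as a competitor in $\Psi_{I'}$. As $\Delta_If\perp X_I$, \eqref{gram} gives
\begin{align*}
\sum_{I'}\Psi_{I'}
&\le\|C_I(F_I^--h_I)+\Delta_If\|^2+s\langle Y_Ih_I,h_I\rangle-s\|R_IC_Ih_I\|^2\\
&\le\Psi_I+\|\Delta_If\|^2-s\|R_IC_Ih_I\|^2.
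\end{align*}
Since $\Psi_Q\le\|\one_QE_0f\|^2$, summation over $I$ yields
$s\sum_{I\subset Q}\|R_IC_I(1+sY_I)^{-1}F_I^-\|^2\le\|\one_Qf\|^2$.
We conclude by Lemma \ref{extra} with $d=\dim\cP$.
\end{proof}

\subsection{A Matrix Hardy Inequality}

The \emph{corners} of an upper triangular matrix $a=(a_{ij})$ are the submatrices $(a_{ij})_{i\le k\le j}$,
one for each $k$. Let $|a|:=(|a_{ij}|)$; all norms below are operator norms on $\ell^2$.
The classical weighted Hardy inequality \cite{m72} states that, if $a_{ij}=b_ic_j\one_{i\le j}$ and all
corners have norm at most $1$, then $\|\,|a|\,\|\le2$.

\begin{lemma}\label{hardy}
Let $U_j,V_i\ge0$ be $m\times m$ matrices such that $\sum_{i\le k\le j}\tr(V_iU_j)\le1$ for every $k$.
Then the matrix $([\tr(V_iU_j)]^{1/2}\one_{i\le j})_{i,j}$ has norm at most $C_m$.
\end{lemma}

\begin{proof}
We may assume that $1\le i,j\le N$. The number $[\tr(V_iU_j)]^{1/2}$ is the Hilbert--Schmidt norm of
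$V_i^{1/2}U_j^{1/2}$. Treating each of its $m^2$ entries separately, we are reduced to the following claim:
if $a_{ij}=\one_{i\le j}\sum_{t=1}^db_t(i)c_t(j)$ has corners of norm at most $1$, then $\|\,|a|\,\|\le C_d$.

The case $d=1$ is Hardy's inequality. Let $d>1$. By a perturbation, and after multiplying the columns by
unimodular numbers, we may assume that $c:=c_d$ has positive entries. Let $s_l:=\sum_{j\ge l}c(j)^2$.
Define an upper triangular matrix $H$, whose last row is zero, by
\[
H_{ll}:=\sqrt{s_{l+1}/s_l},\qquad H_{lj}:=-\frac{c(l)c(j)}{\sqrt{s_ls_{l+1}}}\quad(l<j).
\]
Its rows with $i\le l<N$ form an orthonormal basis of the sequences which are supported in $\{j\ge i\}$
and orthogonal to $c$. Since $\sum_{l<k}c(l)^2/(s_ls_{l+1})\le1/s_k$, Hardy's inequality gives
$\|\,|H|\,\|\le3$. Expanding each row of $a$, we obtain $a=a'H+a''$, where
\[
a'_{il}=\one_{i\le l}\sum_{t<d}b_t(i)(Hc_t)(l),\qquad a''_{ij}=\one_{i\le j}\,b(i)c(j)
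\]
for some sequence $b$. If $i\le k\le l$, then $a'_{il}=\sum_{j\ge k}a_{ij}H_{lj}$, so the corners of $a'$
have norm at most $1$. By induction, $\|\,|a'|\,\|\le C_{d-1}$.
The corners of $a''=a-a'H$ then have norm at most $1+C_{d-1}$.
Therefore $\|\,|a|\,\|\le3C_{d-1}+2(1+C_{d-1})$, which proves the claim.
\end{proof}

\section{Proof of the Two-Weight Characterization}\label{s4}

In this section we prove Theorem \ref{main}. The lower bound is trivial, so assume $\cA+\cT<\infty$.
Let $a(x,y):=[\tr(V(x)U(y))]^{1/2}$. We frequently use
$|V^{1/2}(x)U(y)e|\le a(x,y)|U^{1/2}(y)e|$.

\subsection{Consequences of the $\mathcal A_2$ Condition}

\begin{lemma}\label{local}
Let $t>0$. An operator whose kernel is dominated by $t^{-\lambda}\one_{|x-y|\le t}$, or by
$t^{-1}|x-y|^{1-\lambda}\one_{0<|x-y|\le t}$, has norm $O(\cA)$ from $L^2(\bU)$ to $L^2(\bV)$.
Moreover, $\|T\|<\infty$ for every truncated kernel.
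\end{lemma}

\begin{proof}
Tile $\R^n$ by cubes $Q$ of edge length $2t$. The part of the first operator on $3Q\times Q$ has norm at most
$t^{-\lambda}[\tr(\bV(3Q)\bU(Q))]^{1/2}\lesssim\cA$, and the cubes $3Q$ have bounded overlap.
The other two assertions follow by decomposing dyadically in $|x-y|$ and summing a geometric series.
\end{proof}

Until the end of Subsection \ref{keysub}, both measures are restricted to $\Omega$.
This does not increase $\cA$, and \eqref{test} persists for cubes $Q\subset\Omega$.
By \eqref{par}, $\tr(\bV(Q)P_Q)\le\cA^2\ell(Q)^{2\lambda}$ for all cubes $Q$.
Let $\cD'$ be the grid given by a second shift $v'\in[0,1)^n$, and let $E'_l$ and $\Delta'_J$ be
the corresponding projections in $L^2(\bV)$.

Let $\gamma:=1/(2D)$, and let $r$ be an integer with $2^{(1-\gamma)r}>2\sqrt n$.
Let $\Sigma_k$ be the union of the boundaries of the cubes of $\cD_k$. A cube $J\in\cD'_l$ is \emph{good} if
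\[
\dist(J,\Sigma_{l-j})\ge2^{(1-\gamma)j}\ell(J)\quad\text{whenever }r\le j\le l.
\]
If $J$ is good and $l\ge r$, then $3J$ lies in a cube $I(J)\in\cD_{l-r}$.

\begin{lemma}\label{far}
Let $J\in\cD'_l$ and $h\in L^2(\bU)$.
\begin{enumerate}
\item[\rm(i)] If $h=0$ on $3J$, then $\|\one_J(1-E'_l)Th\|_\bV\lesssim\cA\|h\|_J$.
\item[\rm(ii)] If $J$ is good, $l\ge r$, and $I=I(J)$, then
$\|\Delta'_JT(\one_{\R^n\setminus I}h)\|_\bV\lesssim_r\cA\Lambda_I(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in J$ and $y\notin3J$, let $\rho_x(y)$ be $K(x,y)$ minus its Taylor polynomial in $x$ of degree
$\kappa-1$ at $c_J$. Since $\lambda+\kappa\ge D$,
\begin{equation}\label{taylor}
|\rho_x(y)|+\ell(J)|\nabla\rho_x(y)|\lesssim\ell(J)^{-\lambda}\omega_J(y).
\end{equation}
Both projections annihilate $\cP$, so we may replace $K(x,y)$ by $\rho_x(y)$.
For any cube $Q\supset J$ and any $\xi:J\to\cR$,
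\[
\|\one_J\xi\|_\bV^2\le\tr(\bV(J)P_Q)\sup_{x\in J}|P_Q^{-1/2}\xi(x)|^2
\le\cA^2\ell(Q)^{2\lambda}\sup_{x\in J}\sup_{\|e\|_Q\le1}|\langle\xi(x),e\rangle|^2.
\]
For (i), take $Q=J$ and use \eqref{taylor} and the Cauchy--Schwarz inequality.
For (ii), take $Q=I$; by \eqref{taylor}, $\ell(I)^\lambda\rho_x\one_{\R^n\setminus I}$ belongs to
$C_r\mathcal M_I$.
\end{proof}

\subsection{A Key Estimate}\label{keysub}

Let $\mathcal J$ be a finite family of good cubes of $\cD'$ which are contained in $\Omega$ and have
generation at least $r$. The aim of this subsection is the following estimate.

\begin{proposition}\label{key}
If $f$ is supported in the union of those cubes of $\cD_0$ which lie in $\Omega$, then
\[
\sum_{l\ge r}\sum_{J\in\mathcal J\cap\cD'_l}\|\Delta'_JTE_{l-r}f\|_\bV^2
\lesssim_r(\cA+\cT)^2\|f\|_\bU^2.
\]
\end{proposition}

Let $\cG:=\{I(J):J\in\mathcal J\}$. For $I\in\cD$, let $\Pi_I:=\sum_{J\in\mathcal J,\,I(J)=I}\Delta'_J$,
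and define $M_I\ge0$ on $\cR$ by $\langle M_Ie,e\rangle:=\|\Pi_ITe\|_\bV^2$.
We use the following elementary fact: if two cubes $B$ and $Q$ meet, then there is a cube $B^*$ with
\begin{equation}\label{slide}
3B\cap Q\subset B^*\subset9B\cap Q.
\end{equation}
Indeed, take $B^*=Q$ if $\ell(Q)\le3\ell(B)$, and otherwise slide $3B$ into $Q$.

\begin{lemma}\label{verify}
The family $\cG$ is $C_r$-interior, and \eqref{carl} holds with $P_I$ replaced by $C(\cA+\cT)^2P_I$.
\end{lemma}

\begin{proof}
Let $I=I(J)$, $L=I^{(j)}$, and $y\notin L$. Goodness gives $\dist(y,J)\ge2^{-\gamma(j+r)}\ell(L)$, whence
\[
\ell(L)+|y-c_L|\lesssim_r2^{\gamma j}[\ell(I)+|y-c_I|].
\]
Thus $\omega_I(y)\lesssim_r2^{-j(D-1/2)}\omega_L(y)$. Since $D\ge n+1$, the first assertion follows.

Fix $I\in\cG$ and $e\in\cR$. Let $B_k:=2^kI$, $S_0:=B_0$, and $S_k:=B_k\setminus B_{k-1}$ for $k\ge1$.
The quadratic form on the left-hand side of \eqref{carl}, evaluated at $e$, is at most a constant times
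\[
\sum_{k\ge0}2^{-kD}\sum_{J\in\mathcal J,\,J\subset B_k}\|\Delta'_JTe\|_\bV^2
\le\sum_{k\ge0}2^{-kD}\inf_{p\in\cP}\|\one_{B_k}(Te-p)\|_\bV^2.
\]
Choose $B_k^*$ by \eqref{slide} with $Q=\Omega$, and split $e=\one_{B_k^*}e+\one_{\Omega\setminus B_k^*}e$.
By \eqref{test}, the first part contributes at most
$C\cT^2\sum_k2^{-kD}\|\one_{9B_k}e\|_\bU^2\lesssim\cT^2\|e\|_I^2$.

For the second part, subtract the Taylor polynomial in $x$ at $c_I$.
If $x\in S_i$ with $i\le k$, and $y\in S_j\setminus3B_k$, then $j>k$, and by \eqref{par}
the remainder of the kernel is at most
\[
C2^{(i-j)\kappa}\ell(B_j)^{-\lambda}\le C2^{(i-j)D/2}\ell(B_j)^{-\lambda}.
\]
Let $V_i:=\bV(S_i)$, $U_j:=\ell(B_j)^{-2\lambda}\bU(S_j)$, and $b_j:=2^{-jD/2}\|\one_{S_j}e\|_\bU$.
By the Cauchy--Schwarz inequality on each $S_j$, the second part contributes at most a constant times
\[
\sum_{k\ge0}2^{-kD}\sum_{i\le k}2^{iD}\Big(\sum_{j\ge i}[\tr(V_iU_j)]^{1/2}b_j\Big)^2
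\lesssim\sum_{i\ge0}\Big(\sum_{j\ge i}[\tr(V_iU_j)]^{1/2}b_j\Big)^2.
\]
The definition of $\cA$, applied to $B_k$, shows that $\sum_{i\le k\le j}\tr(V_iU_j)\lesssim\cA^2$.
Hence Lemma \ref{hardy} bounds the last expression by $C\cA^2\sum_jb_j^2\lesssim\cA^2\|e\|_I^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $h\in L^2(\bU)$ and $k_0\ge0$ be arbitrary, and let $\alpha_I$ be the regularized averages of $h$
started at $k_0$. For $I\in\cD_k$ with $k\ge k_0$,
\[
E_kh-F_I[h,k_0]=\alpha_I+\one_{\R^n\setminus I}(E_kh-\alpha_I).
\]
Apply $\Pi_IT$. The first term is controlled by Lemma \ref{verify} and Proposition \ref{emb1}.
Since $\Pi_I$ has at most $2^{rn}$ summands, the second term is controlled by Lemma \ref{far}(ii) and
Proposition \ref{LP}. Therefore
\begin{equation}\label{compare}
\sum_{k\ge k_0}\sum_{I\in\cD_k}\big\|\Pi_IT(E_kh-F_I[h,k_0])\big\|_\bV^2
\lesssim_r(\cA+\cT)^2\|h\|_\bU^2.
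\end{equation}

We use \eqref{compare} twice. First, let $L\in\cD_{k_0}$ be contained in $\Omega$, and let $h\in X_L$.
Then $E_kh=h$ for $k\ge k_0$, and
\[
\sum_{I\subset L}\|\Pi_ITh\|_\bV^2\le\|\one_LTh\|_\bV^2\le\cT^2\|h\|_\bU^2.
\]
Together with \eqref{compare}, this shows that $R_I:=\Pi_IT$ satisfies \eqref{free}, up to the factor
$C_r(\cA+\cT)^2$, in each $Q\in\cD_0$ contained in $\Omega$.
In all other cubes of $\cD_0$, the residuals of $f$ vanish. Thus Proposition \ref{emb2} gives
\[
\sum_{I\in\cD}\|\Pi_ITF_I[f,0]\|_\bV^2\lesssim_r(\cA+\cT)^2\|f\|_\bU^2.
\]
Applying \eqref{compare} again, now with $h=f$ and $k_0=0$, we obtain the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{final}

By Lemma \ref{local}, $\|T\|<\infty$. Choose compactly supported unit vectors $f\in L^2(\bU)$ and
$g\in L^2(\bV)$ with $|\langle Tf,g\rangle|\ge\|T\|/4$.
All the constants are invariant under translations and under the substitution of
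$t^\lambda K(tx,ty)$, $t^{-\lambda}\bU(t\,\cdot)$, and $t^{-\lambda}\bV(t\,\cdot)$ for $K$, $\bU$, and $\bV$.
So we may assume that $f$ and $g$ are supported in $[0,1)^n$.
All functions below are then supported in $\Omega$, and the preceding estimates apply to them.

Let $v$ and $v'$ be independent and uniformly distributed in $[0,1)^n$.
It suffices to show that, for every $N\ge0$,
\begin{equation}\label{goal}
\mathbb E|\langle TE_Nf,E'_Ng\rangle|\le\tfrac18\|T\|+C(\cA+\cT),
\end{equation}
because we may then let $N\to\infty$ and absorb the first term.

\emph{Removal of bad cubes.} Define the good cubes of $\cD$ by exchanging the two grids.
Let $f_{-1}:=f^\flat_{-1}:=E_0f$. For $0\le k<N$, let $f_k:=\sum_{I\in\cD_k}\Delta_If$, and let $f_k^\flat$
be its restriction to the good cubes. Put $f^\flat:=\sum_kf_k^\flat$, and define $g_l$, $g_l^\flat$, and
$g^\flat$ likewise. Given $v$, a cube of $\cD$ is bad with probability at most
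$3n\sum_{j\ge r}2^{-\gamma j}$. Hence $\mathbb E\|E_Nf-f^\flat\|_\bU^2\lesssim2^{-\gamma r}$, and similarly for $g$.
Thus we may replace $E_Nf$ and $E'_Ng$ in \eqref{goal} by $f^\flat$ and $g^\flat$
at the cost of $C2^{-\gamma r/2}\|T\|$.

\emph{Separated scales.} By the Cauchy--Schwarz inequality and Proposition \ref{key},
\[
\Big|\sum_{k<l-r}\langle Tf_k^\flat,g_l^\flat\rangle\Big|
=\Big|\sum_{l\ge r}\langle TE_{l-r}f^\flat,g_l^\flat\rangle\Big|\lesssim_r\cA+\cT.
\]
The terms with $l<k-r$ are treated in the same way, with $T^*$ in place of $T$.

\emph{Comparable scales.} For $t>0$, let $S_w:=w+[0,t)^n$ and
$\theta_t(x):=\prod_{i=1}^n\max\{0,1-|x_i|/t\}$. By Fubini's theorem,
\begin{equation}\label{tent}
T=t^{-n}\int_{\R^n}\one_{S_w}T\one_{S_w}\,dw+T^{(t)},
\end{equation}
where $T^{(t)}$ has the kernel $K(x,y)[1-\theta_t(x-y)]$. This kernel vanishes on the diagonal and is
$O(t^{-1}|x-y|^{1-\lambda})$.
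Let $|k-l|\le r$, and take $t:=\tau2^{-\max\{k,l\}-1}$ with $\tau\in(0,1)$.

Let $l\ge0$ and $J\in\cD'_l$. On $J\times3J$ we apply Lemma \ref{local} to $T^{(t)}$.
On $J\times(\R^n\setminus3J)$ its kernel equals $K$, and we apply Lemma \ref{far}(i). We get
\[
|\langle T^{(t)}f_k^\flat,\Delta'_Jg\rangle|\lesssim_{r,\tau}\cA\|f_k\|_J\|\Delta'_Jg\|_\bV.
\]
By \eqref{sum}, it follows that
$|\langle T^{(t)}f_k^\flat,g_l^\flat\rangle|\lesssim_{r,\tau}\cA\|f_k\|_\bU\|g_l\|_\bV$.
For $l=-1$, this bound follows from Lemma \ref{local} on $\Omega\times\Omega$.

If $S_w$ lies in a cube of $\cD_{k+1}$, then $f_k^\flat$ coincides on $S_w$ with an element of $\cP$,
and \eqref{test} applies. Otherwise $S_w$ lies in the set $Z$ of points whose $\ell^\infty$-distance to
$\Sigma_{k+1}$ is at most $t$. By the Cauchy--Schwarz inequality in $w$, the integral in \eqref{tent}
therefore contributes at most
\[
\cT\|f_k\|_\bU\|g_l\|_\bV+\|T\|\,\|f_k\|_\bU\|\one_Zg_l\|_\bV.
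\]
The set $Z$ depends only on $v$ and contains a given point with probability at most $2n\tau$,
while $g_l$ depends only on $v'$. Hence
$\mathbb E\|\one_Zg_l\|_\bV^2\le2n\tau\,\mathbb E\|g_l\|_\bV^2$.

Summing over $|k-l|\le r$ and collecting all the estimates, we obtain
\[
\mathbb E|\langle TE_Nf,E'_Ng\rangle|
\le C\big(2^{-\gamma r/2}+r\tau^{1/2}\big)\|T\|+C_{r,\tau}(\cA+\cT).
\]
Choosing first $r$ large and then $\tau$ small gives \eqref{goal}, and Theorem \ref{main} is proved.\qed

\section{Applications}\label{s5}

\subsection{Elliptic Families}

\begin{proof}[Proof of Theorem \ref{ell}]
The kernels of $T_{j,\varepsilon}$ are uniformly bounded multiples of truncated kernels of order $\lambda$.
In view of Theorem \ref{main}, we only need to show that
$\cA\lesssim\mathcal N:=\sup_{j,\varepsilon}\|T_{j,\varepsilon}\|$.
After a translation and a dilation, it is enough to consider the unit cube $Q$ centered at the origin.
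(The dilation rescales $\eta_\varepsilon$, but we only use that $\eta_\varepsilon$ tends boundedly to
$\one_{\R^n\setminus\{0\}}$.)

The functions $q_j:=\overline{k_j}/\sum_i|k_i|^2$ are homogeneous of degree $\lambda$ and smooth off the origin.
Fix $\chi\in C_c^\infty$ with $\chi=1$ on $Q$, and let $b_j(x,y):=\chi(x)q_j(x-y)(1+|y|)^{-\lambda}$.
The Fourier transform of $b_j$ in $x$ satisfies
$|\widehat b_j(\xi,y)|\lesssim(1+|\xi|)^{-n-\lambda}$ uniformly in $y$.
For large $|y|$, this holds because the functions $b_j(\cdot,y)$ are uniformly smooth.
For bounded $y$, decompose dyadically in $|x-y|$; the piece of scale $2^{-i}$ contributes
$O(2^{-i(n+\lambda)}(1+2^{-i}|\xi|)^{-2n-1})$.

By Fourier inversion, $b_j$ is an absolutely convergent superposition of products of a bounded function
of $x$ and a bounded function of $y$. Multiplying the kernel of $T_{j,\varepsilon}$ by $b_j$ and summing over $j$,
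we see that the operator with the kernel $\one_Q(x)(1+|y|)^{-\lambda}\eta_\varepsilon(x-y)$ has norm
$O(\mathcal N)$. Let $\varepsilon\to0$ in its bilinear form on bounded, compactly supported functions.
The diagonal carries no mass, because $\bV(\{x\})\bU(\{x\})=0$. Hence the operator
\[
f\mapsto\one_Q\int(1+|y|)^{-\lambda}\,d\bU(y)f(y)
\]
has norm $O(\mathcal N)$. Its rank is at most $m$, and the square of its Hilbert--Schmidt norm equals
$\int(1+|y|)^{-2\lambda}\tr[\bV(Q)\,d\bU(y)]$. The other half of $\cA$ is obtained from the adjoints.
\end{proof}

\subsection{The Cauchy and the Beurling Transforms}

\begin{proof}[Proof of Theorem \ref{cauchy}]
The lower bound follows from Theorem \ref{ell}. For the upper bound, fix $\varepsilon$ and let $T:=T_\varepsilon$.
Let $\cT_1$ be the constant in \eqref{test} when $T$ is tested only on $p(\zeta)=a+b\overline\zeta$ and
$T^*$ only on $p(z)=a+bz$.

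\emph{Step 1: $\|T\|\lesssim\cA+\cT_1$.}
We define $E_k$ and $E'_l$ by means of these two smaller spaces of polynomials.
Sections \ref{s3} and \ref{s4} used only that the spaces have bounded dimension, contain the constants,
and contain the Taylor polynomials subtracted in Lemmas \ref{far} and \ref{verify}.
Here $\kappa=2$, so the last property holds wherever the kernel equals $(z-\zeta)^{-\lambda}$.
It remains to avoid the two scales of truncation.

Apply \eqref{tent} with $t=1/(100\varepsilon)$. By Lemma \ref{local}, $\|T^{(t)}\|\lesssim\cA$.
Thus either $\|T\|\lesssim\cA$, or the functions $f$ and $g$ of Subsection \ref{final} can be chosen
supported in one square $S_w$. Rescale this square to $[0,1)^2$.
The kernel then equals $(z-\zeta)^{-\lambda}$ for $\varepsilon'\le|z-\zeta|\le100$, where
$\varepsilon':=200\varepsilon^2$, and it vanishes unless $\varepsilon'/2\le|z-\zeta|\le200$.
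If $\varepsilon'>1$, Lemma \ref{local} suffices. Otherwise choose $N$ with $2^{-N-1}<\varepsilon'\le2^{-N}$.
For $J\in\cD'_N$ contained in $\Omega$ and $h$ supported in $\Omega$, Lemmas \ref{local} and \ref{far}(i) give
$\|\one_J(1-E'_N)Th\|_\nu\lesssim\cA\|h\|_J$, and likewise for $T^*$. Hence, by \eqref{sum},
\[
|\langle Tf,g\rangle-\langle TE_Nf,E'_Ng\rangle|\lesssim\cA.
\]
In the proof of \eqref{goal} for this $N$, every Taylor polynomial is taken at a pair of points
whose distance lies strictly between $\varepsilon'$ and $100$.
So \eqref{goal} holds with $\cT_1$ in place of $\cT$, and Step 1 follows.

\emph{Step 2: $\cT_1\lesssim\cA+\cT_0$.}
By symmetry, it suffices to test $T$ on $\one_Qp$ with $p(\zeta)=\overline{\zeta-c}$, where $c\in\CC$.
Partition $\CC\setminus\{c\}$ into Whitney squares $B$ such that $|p|\sim\ell(B)$ on $9B$ and the squares
$9B$ have bounded overlap. For $z\in B\cap Q$ and $B^*$ as in \eqref{slide},
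\[
T(\one_Qp)(z)=p(z)T\one_{B^*}(z)+T\big(\one_{B^*}[p-p(z)]\big)(z)+T(\one_{Q\setminus B^*}p)(z).
\]
By the definition of $\cT_0$ and Lemma \ref{local}, the norms of the first two terms in $L^2(B\cap Q,\nu)$
are at most $C(\cA+\cT_0)\ell(B)\mu(B^*)^{1/2}\lesssim(\cA+\cT_0)\|\one_{9B\cap Q}p\|_\mu$.
The squares of these bounds can be summed over $B$.
The third term, and also $T(\one_Qp)(z)$ at $z=c$, is dominated by a constant times
\[
\int_{Q\setminus\{c\}}(|z-c|+|\zeta-c|)^{-\lambda}|p(\zeta)|\,d\mu(\zeta).
\]
Split this integral according to whether $|\zeta-c|\ge|z-c|$ or not. For all $t>0$,
\[
\nu(\{|z-c|\le t\})\int_{|\zeta-c|\ge t}|\zeta-c|^{-2\lambda}\,d\mu(\zeta)\lesssim\cA^2,
\]
and the same holds with $\mu$ and $\nu$ exchanged.
Hardy's inequality therefore bounds both parts in $L^2(\nu)$ by $C\cA\|\one_Qp\|_\mu$.
This proves Step 2 and the theorem.
\end{proof}

\subsection{Pseudo-Differential Operators}

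\begin{proof}[Proof of Corollary \ref{pdo}]
Let $K_j$ be the kernel associated with the symbol $\sigma(x,\xi)[\eta(2^{-j}\xi)-\eta(2^{1-j}\xi)]$.
Integration by parts in $\xi$ gives, for every $M$,
\[
|\partial_x^a\partial_y^bK_j(x,y)|\le C_{\sigma,a,b,M}\,2^{j(\lambda+|a|+|b|)}(1+2^j|x-y|)^{-M}.
\]
As $\lambda>0$, the kernels $\sum_{-N<j\le N}K_j$ of $\operatorname{Op}(\sigma_N)$ are uniformly bounded
multiples of truncated kernels of order $\lambda$.
The map $f\mapsto W_0^{-1}f$ is an isometry from $L^2(W_0^{-1})$ onto $L^2(W_0)$,
so the equivalence follows from Theorem \ref{main}.
For a Schwartz function $f$, we have $\operatorname{Op}(\sigma_N)f\to\operatorname{Op}(\sigma)f$ pointwise,
and Fatou's lemma gives the last assertion.
\end{proof}

\end{document}
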